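\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\nc}{\newcommand}
\nc{\RR}{\mathbb R}\nc{\CC}{\mathbb C}\nc{\VV}{\mathbb V}
\nc{\G}{\mathsf G}\nc{\Hh}{\mathsf H}\nc{\Ss}{\mathsf S}\nc{\K}{\mathsf K}
\nc{\Ll}{\mathsf L}\nc{\T}{\mathsf T}\nc{\Z}{\mathsf Z}\nc{\I}{\mathsf I}
\nc{\Gl}{\mathsf{GL}}\nc{\Or}{\mathsf O}
\nc{\ag}{\mathfrak a}\nc{\bg}{\mathfrak b}\nc{\cg}{\mathfrak c}\nc{\dg}{\mathfrak d}
\nc{\eg}{\mathfrak e}\nc{\fg}{\mathfrak f}\nc{\ggo}{\mathfrak g}\nc{\hg}{\mathfrak h}
\nc{\ig}{\mathfrak i}\nc{\kg}{\mathfrak k}\nc{\lgo}{\mathfrak l}\nc{\mg}{\mathfrak m}
\nc{\ngo}{\mathfrak n}\nc{\pg}{\mathfrak p}\nc{\sg}{\mathfrak s}\nc{\ug}{\mathfrak u}
\nc{\zg}{\mathfrak z}\nc{\glg}{\mathfrak{gl}}\nc{\sog}{\mathfrak{so}}
\nc{\la}{\langle}\nc{\ra}{\rangle}\nc{\mm}{\mathbf m}
\nc{\mcv}{\mathcal H}\nc{\mca}{\mathcal M}\nc{\jca}{\mathcal J}
\nc{\zca}{\mathcal Z}\nc{\rca}{\mathcal R}
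\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Rm}{Rm}\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{teointro}{Theorem}
\renewcommand{\theteointro}{\Alph{teointro}}
\newtheorem{corintro}[teointro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

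\title{Asymptotics of immortal homogeneous Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotics of every immortal homogeneous Ricci flow solution on a simply-connected manifold. In a suitable frame the metric grows like a product of rational powers of $t$, $\log t$, $\log\log t,\dots$, with exponents independent of the initial metric. Arbitrarily many logarithms occur. As an application, the rescaled solution approaches its limit soliton either at a polynomial rate or at the exact rate $(\log t)^{-1/2}$.
\end{abstract}

\maketitle

\section{Introduction}

A Ricci flow solution $(M^n,g(t))$ is \emph{homogeneous} if a connected Lie group $\G$ acts transitively by isometries of every $g(t)$, and \emph{immortal} if it exists for all $t\ge0$. We always take $M=\G/\Hh$ simply connected, the action effective and $\Hh$ compact. Homogeneous metrics on $\RR^n$, in particular solvmanifolds, give immortal solutions \cite{Laf15}. Blow-downs of immortal solutions subconverge to expanding solitons \cite{BL18}, and these are solvsolitons \cite{BL23}. B\"ohm and Lafuente proved that on a solvable Lie group of real type the limit is unique and does not depend on the initial metric \cite[Theorem A]{BL19}. The recent preprint \cite{BD26} extends this to all immortal homogeneous solutions.

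These results concern the limit. Our first main result describes the solution itself. Set $\ell_0(t)=t$ and $\ell_{j+1}=\log\ell_j$.

\begin{teointro}\label{thmA}
Suppose that $M=\G/\Hh$ admits an immortal $\G$-invariant Ricci flow solution. Then there are a simply-connected, completely solvable Lie group $\Ss_0$, a left-invariant coframe $\theta^1,\dots,\theta^n$ on it, an integer $0\le m\le n$ and functions
\[
 w_i(t)=t^{a_{i1}}(\log t)^{a_{i2}}\cdots\ell_{m-1}(t)^{a_{im}},\qquad a_{ij}\in\mathbb Q,
\]
with the following property. For every $\G$-invariant solution $g(t)$ there are diffeomorphisms $\varphi_t:\Ss_0\to M$ and a positive definite matrix $(c_{ik})$ such that, uniformly on $\Ss_0$,
\[
 \varphi_t^*g(t)=\sum_{i,k}\big(c_{ik}+o(1)\big)\sqrt{w_i(t)w_k(t)}\;\theta^i\otimes\theta^k
 \qquad(t\to\infty).
\]
The $m$ columns of $(a_{ij})$ are non-zero and pairwise orthogonal. If $\Ss_0$ is unimodular, then $\varphi_t$ does not depend on $t$.
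\end{teointro}

We call $\Ss_0$ the \emph{shadow} and $m$ the \emph{depth} of $\G/\Hh$. The shadow is constructed from the Lie algebras of $\G$ and $\Hh$; for solvable groups one deletes the imaginary parts of the roots, as in \cite{GW88}, \cite{CKL}. The depth and the exponents are computed from $\Ss_0$ by geometric invariant theory. Explicit asymptotics were known in low dimensions \cite{IJ92}, \cite{IJL06} and for special nilpotent groups \cite{Pay10}, \cite{Wil13}. Theorem \ref{thmA} gives at once

\begin{corintro}\label{corB}
For any two immortal $\G$-invariant solutions there are $C\geq1$ and diffeomorphisms $\psi_t$ such that $C^{-1}g_1(t)\le\psi_t^*g_2(t)\le C\,g_1(t)$ on all of $M$, for all $t\ge0$.
\end{corintro}

The depth also governs the speed of convergence. For homogeneous manifolds set
\[
 \Delta_k(g,\bar g)=\min_u\sum_{j=0}^k\big|u^*\nabla^j\Rm_g-\nabla^j\Rm_{\bar g}\big|,
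\]
where $u$ runs through the linear isometries between tangent spaces. A lower bound for $\Delta_k$ excludes faster $C^{k+2}$ convergence in every gauge.

\begin{teointro}\label{thmC}
In the situation of Theorem \ref{thmA} there is a solvsoliton $(\bar\Ss,\bar g)$, determined by $\Ss_0$ and flat exactly when $m=0$, such that for every $\G$-invariant solution $g(t)/t$ converges to $\bar g$ in Cheeger-Gromov topology. For $k\ge n^2$ the function $\Delta(t)=\Delta_k(g(t)/t,\bar g)$ satisfies:
\begin{itemize}
\item[(i)] if $m=0$, then $\Delta(t)=O(t^{-N})$ for all $N$;
\item[(ii)] if $m=1$, then $\Delta(t)=O(t^{-\epsilon})$ for some $\epsilon>0$;
\item[(iii)] if $m\ge2$, then $C^{-1}(\log t)^{-1/2}\le\Delta(t)\le C(\log t)^{-1/2}$ for large $t$.
\end{itemize}
In suitable charts the upper bounds hold for the metrics, in every $C^k$ norm on compact sets.
\end{teointro}

Thus no intermediate rate occurs, and in case (iii) no choice of initial metric speeds up the convergence. For solvable groups we obtain a sharp form of \cite[Theorem A]{BL19}:

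\begin{corintro}\label{corD}
On a simply-connected solvable Lie group without flat left-invariant metrics, the scalar-curvature-normalized flow of every left-invariant metric converges to the same non-flat solvsoliton, with error $O((\log t)^{-1/2})$ in the unnormalized time $t$.
\end{corintro}

This rate is attained already in dimension three: see Remark \ref{rem_s3}. Our last result shows that Theorem \ref{thmA} cannot be stated with a fixed number of logarithms.

\begin{teointro}\label{thmE}
For every $m\ge2$ there is a unimodular, completely solvable Lie group of depth $m$.
\end{teointro}

Iterated logarithms were found in gradient flows of quiver representations by Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP}, whose zigzag quivers we use for Theorem \ref{thmE}. Their appearance in general moment map flows was conjectured by Ib\'a\~nez N\'u\~nez \cite{IN23} and proved by Lam \cite{Lam26}. Theorem \ref{thm_KN} below is a version of this for real representations. The main work here is to reduce the Ricci flow to such a flow: the relevant energy is not convex in general, and the brackets may be unbounded.

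We do not claim the uniqueness of the limit as new. Neither do we claim priority for Corollary \ref{cor_Rn}, which says that $M$ is diffeomorphic to $\RR^n$; see \cite{BD26} for characterizations of immortality. The proofs below do not use \cite{BD26}.

Section \ref{sec_prelim} collects known facts, and Section \ref{sec_KN} treats the moment map flow. In Section \ref{sec_killing} we show that Killing fields with imaginary spectrum almost vanish somewhere at late times. This is used in Section \ref{sec_fast} to show that every solution is asymptotic, to all orders in $1/t$, to a solution on a solvable group of real type. In Section \ref{sec_slow} we pass to the shadow, at the cost of a polynomially small error. Theorem \ref{thmA} and the upper bounds follow in Section \ref{sec_proof}. The lower bound is proved in Section \ref{sec_lower}, and Theorem \ref{thmE} in Section \ref{sec_ex}.

\section{Solvmanifolds and solitons}\label{sec_prelim}

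In this section we fix notation and state the results on solitons that we use. Positive constants $c,C,\epsilon$ may depend on the solution and change from line to line.

Let $P=\Or(n)\backslash\Gl(n)$ be the space of scalar products $[h]=\la h\,\cdot,h\,\cdot\ra$ on $\RR^n$. We give it the symmetric metric for which $s\mapsto[e^{sA}h]$, with $A$ symmetric, is a geodesic of speed $|A|$. Then $\Gl(n)$ acts isometrically from the right, and the Ricci flow has velocity $-\Ric$. Nearest point projections onto complete totally geodesic submanifolds are smooth and $1$-Lipschitz. If $S(A)$ is the symmetric part of an endomorphism, then
\begin{equation}\label{eq_sym}
 |A|^2=2|S(A)|^2-\tr A^2 .
\end{equation}

\begin{remark}\label{rem_av}
Let $J$ be semisimple with imaginary spectrum, let $\T(J)$ be the closure of $e^{\RR J}$, and let $P^J$ be the set of scalar products for which $J$ is skew. The spectral projections of $J$ are polynomials in $J$ depending only on the spectrum. So averaging over $\T(J)$ depends continuously on $J$ within a conjugacy class, and the average of $g$ has distance $O(|S_g(J)|)$ from $g$ when $|S_g(J)|$ is small. A vector normal to $P^J$ has average zero.
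\end{remark}

Let $\sg=(\RR^n,\mu)$ be a solvable Lie algebra with nilradical $\ngo$ and roots $\lambda_1,\dots,\lambda_n:\sg\to\CC$. The metric $[h]$ on $\sg$ is isometric to the standard metric on $(\RR^n,h\cdot\mu)$, where $h\cdot\mu=h\mu(h^{-1}\cdot,h^{-1}\cdot)$. Let $\pi$ be the derivative of this action, $B$ the Killing form and $\mcv$ the vector dual to $\tr\ad$. Then
\[
 \Ric=\Ric^\star-S(\ad\mcv),\qquad
 \tr(\Ric^\star A)=\tfrac14\la\pi(A)\mu,\mu\ra-\tfrac12\tr(BA).
\]
The \emph{unimodular flow} $g'=-2\ric^\star$ differs from the Ricci flow by time-dependent inner automorphisms, and equals it if $\sg$ is unimodular \cite{BL18}. It is the negative gradient flow of $E/2$, where
\begin{equation}\label{eq_E}
 E=-\tr\Ric^\star=\tfrac14|\mu|^2+\tfrac12\sum_i\big(|\Re\lambda_i|^2-|\Im\lambda_i|^2\big).
\end{equation}

We say that $\sg$ is of \emph{real type} if each $\ad X$ is nilpotent or has a non-imaginary eigenvalue; unlike \cite{BL19} we allow abelian $\sg$. Then each $\Im\lambda_i$ is a linear combination of the $\Re\lambda_j$. For an orthonormal basis $e_a$ of $\ngo^\perp$ one has $E\ge\sum_a|S(\ad e_a|_\ngo)|^2\ge\sum_i|\Re\lambda_i|^2$. Hence
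\begin{equation}\label{eq_real}
 |\mu|^2\le CE\le C|\scal|
\end{equation}
for all metrics, with $C$ depending only on $\sg$. If $\sg$ is \emph{completely solvable}, that is, if all roots are real, then $C=4$ works.

A \emph{solvsoliton} is a solvmanifold whose Ricci endomorphism is a multiple of the identity plus a derivation. By \cite[Section 4]{Lau11}, a non-flat one has an orthogonal decomposition $\sg=\ag\oplus\ngo$ with $\ag$ abelian, and $\ad Y$ is normal and not skew for $0\ne Y\in\ag$. After scaling,
\begin{equation}\label{eq_sol}
 \Ric^\star=\tfrac12(D-\Id),
\end{equation}
where $D$ is a symmetric derivation, zero on $\ag$ and positive on $\ngo$. Every solvsoliton is isometric to a completely solvable one.

\begin{theorem}[\cite{Boh15}, {\cite[Theorem 1, Corollary 2]{BL18}}, {\cite[Corollary B]{BL23}}]\label{thm_blow}
An immortal homogeneous solution satisfies $|\Rm|\le C/t$. For any $t_k\to\infty$ the blow-downs $g(t_kt)/t_k$, pulled back to a ball in the tangent space, subconverge smoothly to a solution which is locally isometric to the flow $(\bar M,\bar g(t))_{t>0}$ of a simply-connected, possibly flat, solvsoliton. If $M$ is diffeomorphic to $\RR^n$, the convergence holds in pointed Cheeger-Gromov topology.
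\end{theorem}

\begin{remark}\label{rem_time}
In Theorem \ref{thm_blow}, $\bar g(t)$ is isometric to $t\,\bar g(1)$. Indeed, on a non-flat limit $|\scal|=s/(t+c)$ with $c\ge0$, and $s=\scal^2/(2|\Ric|^2)\ge s_n>0$ by \eqref{eq_real}. Suppose $c>0$ for some limit. Then $\sigma(t)=t|\scal(g(t))|$ has $\liminf\sigma=0$ and $\limsup\sigma\ge s_n$. So there are $t_k\to\infty$ with $\sigma(t_k)=s_n/2$ and $\sigma'(t_k)\le0$. A limit along these times has $c>0$, so $st/(t+c)$ has positive derivative, a contradiction.
\end{remark}

\section{Iterated logarithms for the moment map}\label{sec_KN}

The main result of this section is Theorem \ref{thm_KN}; compare \cite{HKKP}, \cite{IN23}, \cite{Lam26}.

Let $\Ll\subset\Gl(n)$ be the identity component of a real algebraic group stable under transposition. Let $\pg\subset\lgo$ be the symmetric elements, and $P_\Ll=\{[h]:h\in\Ll\}$. Let $\VV$ be a sum of tensor spaces over $\RR^n$. For $v\in\VV$ define $\mm(v)\in\pg$ by $\la\mm(v),A\ra=\la Av,v\ra$. The function $f_v([h])=\frac12|hv|^2$ on $P_\Ll$ is convex, with gradient $\mm(hv)$. A curve $x:[t_0,\infty)\to P_\Ll$ is a \emph{solution for $v$} if $x'=-\nabla f_v$. It is an \emph{almost solution} if $e_x=|x'+\nabla f_v|$ is integrable. Convexity gives
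\begin{equation}\label{eq_contr}
 \dist(x(t),y(t))\le\dist(x(t_1),y(t_1))+\int_{t_1}^t(e_x+e_y),\qquad t\ge t_1.
\end{equation}

For $\beta\in\pg$ with rational eigenvalues let $\Ll_\beta$ be the identity component of its centralizer. Let $\Ll'\subset\Ll_\beta$ be the connected subgroup with Lie algebra $\lgo'=\lgo_\beta\cap\beta^\perp$. Both groups are of the same kind as $\Ll$.

\begin{definition}\label{def_nf}
The vector $0$ is in \emph{normal form of depth $0$}. A vector $v$ is in \emph{normal form of depth $m\geq1$ with labels $\beta_1,\dots,\beta_m$} if $\beta=\beta_1\in\pg$ has rational eigenvalues and $v=v_1+w+u$, where:
\begin{itemize}
\item[(i)] $\beta v_1=v_1\ne0$, $\beta w=w$, and $u$ is a sum of eigenvectors of $\beta$ with eigenvalues larger than $1$;
\item[(ii)] $\mm(v_1)$ is a multiple of $\beta$;
\item[(iii)] $w\perp\lgo'v_1$, and $w$ is in normal form with labels $\beta_2,\dots,\beta_m$ for $\Ll_*$, the identity component of the stabilizer of $v_1$ in $\Ll'$.
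\end{itemize}
\end{definition}

Here $\mm(v_1)=\kappa\beta$ with $\kappa=|v_1|^2/|\beta|^2$. If $\zeta\in\lgo$ and $[\beta,\zeta]=r\zeta$, then
\begin{equation}\label{eq_zeta}
 |\zeta v_1|^2-|\zeta^tv_1|^2=\kappa\la\beta,[\zeta^t,\zeta]\ra=-\kappa r|\zeta|^2 .
\end{equation}
So $\Ll_*$ is stable under transposition. Moreover, an element $A\in\pg$ which annihilates $bv_1$ for some $b\in\Ll_\beta$ has no components with $r<0$, and therefore lies in $\lgo_\beta$. If $Av_1=0$, then also $A\perp\beta$, so $A\in\pg_*=\pg\cap\lgo_*$.

The labels commute and are pairwise orthogonal, whence $m\le n$. Set
\[
 \Lambda(t)=\prod_{j=1}^m\ell_{j-1}(t)^{-\beta_j/2}=t^{-\beta/2}\Lambda_*(\log t),
\]
where $\Lambda_*$ is the curve belonging to $w$. If $v_2$ is the first summand of $w$, induction gives
\begin{equation}\label{eq_exp}
 \sqrt t\,\Lambda(t)v=
 \begin{cases}v_1+O(t^{-\epsilon}),&m=1,\\
 v_1+(\log t)^{-1/2}(v_2+o(1)),&m\ge2.\end{cases}
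\end{equation}

Call $v$ \emph{null} if $0\in\overline{\Ll v}$. We use the following facts from \cite{RS90}, \cite{BL20}. The null vectors form a closed cone, on which $\mm$ vanishes only at $0$. The closure of an orbit $\Ll v$ contains a unique closed orbit. This orbit contains a zero of $\mm$, whose stabilizer is stable under transposition, and it contains $\lim_{s\to\infty}e^{-sA}v$ for some $A\in\pg$.

\begin{lemma}\label{lem_nf}
The orbit of a null vector contains a vector in normal form.
\end{lemma}

\begin{proof}
Let $v\ne0$. By the stratification theorem \cite{HSS08}, \cite{BL20} there is $\beta\in\pg$ such that, after moving $v$ in its orbit, $v=v_0+u$ with $\beta v_0=v_0$, $u$ as in (i), and $v_0$ not null for $\Ll'$. Up to scaling, $\beta$ is the shortest point in the convex hull of some weights of a maximal split torus. So it has rational eigenvalues.

Let $v_1\in\overline{\Ll'v_0}$ be a zero of the moment map of $\Ll'$; then (ii) holds. Acting with $\Ll'$, we may assume that $e^{-sA}v_0\to v_1$ for a real diagonalizable $A\in\lgo'$. Then $A\in\lgo_*$, and acting with $\Ll_*$ we may assume that $A\in\pg_*$. Let $\VV_1$ be the $1$-eigenspace of $\beta$ and $N=\VV_1\cap(\lgo'v_1)^\perp$. Denote by a superscript $+$ the sum of the positive eigenspaces of $A$. The map
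\[
 (\lgo')^+\times N^+\to v_1+\VV_1^+,\qquad(\zeta,w)\mapsto e^\zeta(v_1+w),
\]
is a submersion at the origin, so its image contains $e^{-sA}v_0$ for large $s$. Hence we may take $v_0=v_1+w$ with $w\in N$ null for $\Ll_*$. As $\Ll_*$ preserves $N$, induction on $\dim\Ll$ completes the proof.
\end{proof}

\begin{theorem}\label{thm_KN}
If $v$ is in normal form, then $x(t)\Lambda(t)^{-1}$ converges in $P_\Ll$ for every almost solution $x$ for $v$.
\end{theorem}

\begin{proof}
It suffices to treat solutions. Indeed, by \eqref{eq_contr} an almost solution $x$ stays within $\int_{t_1}^\infty e_x$ of the solution through $x(t_1)$, so $x\Lambda^{-1}$ is then Cauchy. The same remark applies to each step below. We use induction on $m$, the case $m=0$ being trivial.

Let $\Ll_1\subset\Ll$ be a subgroup of the same kind. Every point of $P_\Ll$ is $[e^\eta h]$ with $h\in\Ll_1$ and $\eta\in\pg\cap\pg_1^\perp$. Here $[h]$ is the foot point on $P_{\Ll_1}$, and $\delta=|\eta|$ is the distance to it. Along a solution for any vector $v$, the first variation formula gives
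\begin{equation}\label{eq_F1}
 \tfrac12(\delta^2)'=-\la\eta hv,hv\ra-2\int_0^1|e^{s\eta}\eta hv|^2\,ds .
\end{equation}
In these frames the differential of the projection depends only on $\eta$, and is the orthogonal projection at $\eta=0$. So for bounded $\delta$ the foot point has velocity
\begin{equation}\label{eq_F2}
 -\mm(e^\eta hv)_{\pg_1}+O\big(\delta\,|\mm(e^\eta hv)|\big).
\end{equation}

\emph{Step 1: solutions for $v_0=v_1+w$ in $P_{\Ll'}$.} We apply these formulas to $\Ll_*\subset\Ll'$, with $\mm$ the moment map of $\Ll'$, and put $z=hw$. We have $\mm(v_1)=0$, and both $z$ and $\pg_*z$ are orthogonal to $\lgo'v_1$. For bounded $\delta$ and small $z$, Taylor expansion in $\eta$ therefore gives
\begin{gather*}
 \mm(v_1+z)=\mm(z),\qquad \mm(e^\eta(v_1+z))=O(\delta+|z|^2),\\
 \mm(e^\eta(v_1+z))_{\pg_*}=\mm(z)_{\pg_*}+O(\delta^2+\delta|z|^2).
\end{gather*}
Thus the foot point solves the equation for $w$ with error $O(\delta^2+|z|^4)$. Moreover $|\eta v_1|\ge c\delta$, and $|\mm(z)_{\pg_*}|\ge c|z|^2$ because $z$ is null for $\Ll_*$. We obtain
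\[
 (\delta^2)'\le-c\delta^2+C|z|^4,\qquad(|z|^2)'\le-c|z|^4+C|z|^2\delta^2 .
\]
For small $\gamma>0$ the function $\Phi=|z|^2+\gamma\delta^2$ hence satisfies $\Phi'\le-c(|z|^4+\delta^2)$ wherever it is small. If $\Phi$ is small at one time, then $\Phi\to0$ and the foot point is an almost solution for $w$.

Such solutions exist, since $w$ is null. Any other solution stays at bounded distance from one of them. For it $\delta$ is bounded and $z\to0$, so $\delta\to0$ and $\Phi$ becomes small as well. By induction, every solution $y$ for $v_0$ in $P_{\Ll'}$ has the property that $y\Lambda_*^{-1}$ converges. Also $f_{v_0}(y)\to\frac12|v_1|^2$.

\emph{Step 2: solutions for $v_0$ in $P_{\Ll_\beta}=\RR\times P_{\Ll'}$.} Write $x=y\,e^{-s\beta}$. The equations are
\[
 (e^{2s})'=4f_{v_0}(y)/|\beta|^2,\qquad y'=-e^{-2s}\nabla f_{v_0}(y).
\]
So $y$ is a solution as in Step 1 in the time $\sigma=\int e^{-2s}dt$, and $e^{2s}=O(t)$ shows that $\sigma\to\infty$. Hence $e^{2s}/t$ has a positive limit, and so have $\sigma/\log t$ and all $\ell_j(\sigma)/\ell_{j+1}(t)$. Therefore $x\Lambda^{-1}$ converges.

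\emph{Step 3: solutions for $v$.} At bounded distance from $[\Lambda(t)]$ we have $|hv_0|=O(t^{-1/2})$ and $|hu|=O(t^{-1/2-\epsilon})$. So $\nabla f_v-\nabla f_{v_0}$ is integrable there. Since $\mm(hv_0)\in\lgo_\beta$ for $h\in\Ll_\beta$, the curves of Step 2 are solutions for $v_0$ in $P_\Ll$, and almost solutions for $v$. By \eqref{eq_contr} every solution for $v$ stays at bounded distance from $[\Lambda(t)]$, and is then an almost solution for $v_0$.

It remains to treat solutions for $v_0$ in $P_\Ll$. These too stay at bounded distance from $[\Lambda(t)]$. We use $\Ll_1=\Ll_\beta$. The vectors $\sqrt t\,hv_0$ are bounded and accumulate only in $\Ll_\beta v_1$. The discussion after \eqref{eq_zeta} gives $|\eta hv_0|^2\ge c\delta^2/t$, while $\la\eta hv_0,hv_0\ra=0$. Now \eqref{eq_F1} yields $\delta=O(t^{-\epsilon})$. By \eqref{eq_F2} the foot point is an almost solution for $v_0$, and Step 2 applies.
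\end{proof}

\section{Killing fields along immortal solutions}\label{sec_killing}

The aim of this section is Proposition \ref{prop_K}. Let $(\bar M,\bar g)$, with $\bar g=\bar g(1)$, be a simply-connected solvsoliton as in Theorem \ref{thm_blow}. Let $\I$ be the identity component of its isometry group and $\K$ the isotropy group of a point $\bar p$. As $\bar M$ is contractible, $\K$ is a maximal compact subgroup. We regard $\ig$ as the algebra of Killing fields, and write $r(Y)$ for the spectral radius of $\ad Y$ on $\ig$.

\begin{lemma}\label{lem_spec}
Let $\ggo'\subset\ig$ be a transitive subalgebra and $Y\in\ggo'$. If $\ad Y$ has real, respectively imaginary, spectrum on $\ggo'$, then the same holds on $\ig$.
\end{lemma}

\begin{proof}
Let $F$ be the elliptic, respectively hyperbolic, Jordan component of $\ad Y$. It is a semisimple derivation which vanishes on $\ggo'$ and on the center $\zg$ of $\ig$. We show that $F=0$.

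Since $\I=\K\G'$, the conjugates of $F$ under $\Ad\I$ form a compact set. So $\I$ preserves a scalar product on their span $\mathcal W$. The ideal $\bg=\{Z:\ad Z\in\mathcal W\}$ contains $\zg$ and $F\ig$, and $\bg/\zg$ has an invariant scalar product. A non-zero semisimple part of $\bg/\zg$ would lift to a compact semisimple ideal of $\ig$. That ideal would lie in $\kg$, contrary to effectiveness. So $[\bg,\bg]\subset\zg$. For $Z\in F\ig$ the conjugate of $F$ by $\exp(sZ)$ is then $F-s\ad(FZ)$. It is bounded, so $FZ\in\zg$. Thus $F^3=0$, and $F=0$.
\end{proof}

A homogeneous Ricci soliton is semi-algebraic with respect to its isometry group \cite{Jab15}. The structure theorem \cite[Theorem 4.6]{LL14} then gives $\ig=\ug\ltimes\ngo_\I$, where $\ngo_\I$ is the nilradical and $\ug\supset\kg$ is reductive. It also gives a derivation $D_\I$ of $\ig$, zero on $\ug$ and positive definite on $\ngo_\I$, which up to an inner derivation generates the self-similarity of the flow. Precisely, for each $t>0$ there is an isometry
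\begin{equation}\label{eq_Psi}
 \Psi_t:(\bar M,\bar g(t)/t)\to(\bar M,\bar g)\quad\text{with}\quad(\Psi_t)_*=t^{-D_\I/2}\ \text{ on }\ig .
\end{equation}
In the flat case $\ug=\sog(n)$, and $\Psi_t$ is a dilation.

\begin{lemma}\label{lem_sol}
Let $\cg$ be a Lie algebra with a scalar product, and let $L,\epsilon>0$. For all large $\tau$ the following holds. Let $\rho:\cg\to\ig$ be a homomorphism such that, for all unit vectors $X$, $\ad\rho X$ has imaginary spectrum and $|\rho X|+|\nabla\rho X|\le L$ at $\bar p$. Then there is a point at which, with respect to $\bar g(\tau)/\tau$ and for all unit $X$,
\[
 |\rho X|\le\epsilon,\qquad|\nabla\rho X|\le\sqrt n\,r(\rho X)+\epsilon .
\]
\end{lemma}

\begin{proof}
The algebra $\ug=\ig/\ngo_\I$ acts faithfully and completely reducibly on the sum $W$ of the composition factors of the $\ig$-module $\ig$. Let $\mathsf U$ be the identity component of the Zariski closure of the corresponding group, and $\hat\ug$ its Lie algebra. Choose a $\K$-invariant scalar product on $W$ for which $\mathsf U$ is stable under transposition \cite{Mos55}.

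We claim that $\kg$ is the full skew part of $\hat\ug$. Write $\ig=\kg\oplus\bar\sg$ with $\bar\sg$ completely solvable. By Lemma \ref{lem_spec}, $\bar\sg$ acts on $W$ by real triangular matrices, and so does its algebraic hull $\hat\sg$. The space $\kg+\hat\sg$ contains $[\hat\ug,\hat\ug]=[\ug,\ug]$, so it is a subalgebra. It is generated by algebraic subalgebras, hence equals $\hat\ug$. Since $\hat\sg$ has no non-zero skew elements, the claim follows.

Let $\rho_\ug$ be the $\ug$-component of $\rho$, and let $\rho_0$ have minimal norm in the closure of its $\mathsf U$-orbit. For $A_i=\rho_0e_i$, with $e_i$ an orthonormal basis of $\cg$, minimality means $\sum[A_i,A_i^t]=0$. Taking the trace of this over an invariant subspace shows that its orthogonal complement is invariant. So $\rho_0(\cg)$ is completely reducible. Having imaginary spectrum, it generates a relatively compact group, and after conjugation $\rho_0(\cg)\subset\kg$. The group $\mathsf U$ acts on $\ug$ by inner automorphisms. Thus suitable conjugates $\Ad(a)\rho_\ug$, $a\in\I$, are arbitrarily close to $\rho_0$. At $\bar p$ we have $\rho_0X=0$ and $|\nabla\rho_0X|\le\sqrt n\,r(\rho X)$.

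If now $\rho_j\to\rho$ and $\tau_j\to\infty$, then $\tau_j^{-D_\I/2}\rho_j\to\rho_\ug$. So for large $j$ the point $(a\Psi_{\tau_j})^{-1}(\bar p)$ works for $\rho_j$. The admissible $\rho$ form a compact set, and the lemma follows.
\end{proof}

We need limits of Killing fields, as in \cite[\S6]{Heb98} and \cite[\S9]{BL18}. Consider blow-downs converging as in Theorem \ref{thm_blow}, with base points $p_k$. A Killing field is determined by $(X,\nabla X)$ at one point, through a linear ODE whose coefficients are given by the curvature. So Killing fields for which these data are bounded subconverge smoothly, together with their brackets, and the limits extend to $\bar M$. In this way $\ggo$ subconverges to a subalgebra $\bar\ggo\subset\ig$ of the same dimension.

Given $q\in\bar M$, we continue along a curve in steps of fixed length. This yields points $q_k\in M$ around which the metrics and the Killing fields converge to those around $q$. Elements of $\G$ taking $p_k$ to $q_k$ subconverge to an isometry which takes $\bar p$ to $q$ and preserves $\bar\ggo$. Hence the normalizer $\ggo'$ of $\bar\ggo$ in $\ig$ is transitive. Now let $X_k\in\ggo$ converge to $Y$. Since $[Y,\ggo']\subset\bar\ggo$, Lemma \ref{lem_spec} shows:
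\begin{equation}\label{eq_lim}
 \begin{gathered}
 \text{if all $\ad X_k$ have imaginary spectrum, so has $\ad Y$ on $\ig$;}\\
 \text{if their spectra tend to zero, then $r(Y)=0$.}
 \end{gathered}
\end{equation}

\begin{proposition}\label{prop_K}
Let $g(t)$ be an immortal $\G$-invariant solution. Let $\cg\subset\ggo$ be a subalgebra all of whose elements have imaginary spectrum on $\ggo$. Then there are points $p_t\in M$ such that for all $X\in\cg$
\[
 |X|_{g(t)}(p_t)=o(\sqrt t),\qquad|\nabla X|_{g(t)}(p_t)=O(1).
\]
\end{proposition}

\begin{proof}
Fix a scalar product on $\cg$ and set
\[
 N(t)=\inf_{p\in M}\ \max_{|X|=1}\big(t^{-1/2}|X|_{g(t)}+|\nabla X|_{g(t)}\big)(p).
\]
We first show that $N$ is bounded on $[1,\infty)$. Otherwise choose $t_k\to\infty$ with $N_k:=N(t_k)\ge\frac12\sup_{[1,t_k]}N\to\infty$, such that the blow-downs along $t_k$ converge to a soliton. Take $\tau$ from Lemma \ref{lem_sol} for this soliton, for $L=3$ and $\epsilon=\frac14$, and for $\cg$ with the zero bracket. Choose $p_k$ at which the maximum above, at time $t_k/\tau$, is at most $3N_k$. By homogeneity we may use the $p_k$ as base points.

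The fields $X/N_k$ subconverge to fields $\rho X$. These commute, and $r(\rho X)=0$ by \eqref{eq_lim}. By Remark \ref{rem_time} the lemma applies between the times $1/\tau$ and $1$. It gives a point of $\bar M$ at which $|\rho X|+|\nabla\rho X|\le\frac12$ at time $1$, for all unit $X$. Hence $N(t_k)<N_k$ for large $k$, which is absurd.

Now let $t_k\to\infty$ and $\epsilon>0$ be arbitrary. We repeat the argument with $L=1+\sup N$, with the original bracket on $\cg$, and without dividing by $N_k$. The curvature bound gives $r(\rho X)\le CL$, with $C$ independent of the limit. So along a subsequence there are points with $|X|\le2\epsilon\sqrt{t_k}$ and $|\nabla X|\le\sqrt n\,CL+2\epsilon$ for all unit $X$. This proves the proposition.
\end{proof}

\begin{corollary}\label{cor_Rn}
If $M=\G/\Hh$ admits an immortal $\G$-invariant solution, then $\Hh$ is a maximal compact subgroup, and $M$ is diffeomorphic to $\RR^n$.
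\end{corollary}

\begin{proof}
Let $\mathsf C\supset\Hh$ be maximal compact and $\cg$ the semisimple part of its Lie algebra. The space $\mathsf C/\Hh$ is homotopy equivalent to $M$, hence simply connected, so $\cg$ is transitive on it. If the fields in $\cg$ have a common zero, then $\cg$ is conjugate into $\hg$. It then lies in $\hg$ for dimension reasons, and $\mathsf C=\Hh$.

Use the metrics $g(t)/t$, and let $f=(\sum|X_i|^2)^{1/2}$ for a basis $X_i$ of $\cg$. Given $L$, we claim that $|\nabla f|\ge c>0$ wherever $f>0$ is small enough and $|\nabla X_i|\le L$. Suppose that this fails along a sequence. Then $X\mapsto-\nabla X$ subconverges to a representation of $\cg$ on $\RR^n$, and $X\mapsto X/f$ subconverges to a non-zero $1$-cocycle. Since $\nabla f\to0$, this cocycle is orthogonal to all coboundaries. That contradicts Whitehead's lemma.

Finally $|\nabla^2X|\le C|X|$. So for large $t$ the downward gradient line of $f$ from the point $p_t$ of Proposition \ref{prop_K} reaches a zero of $f$ after a short distance.
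\end{proof}

\section{Reduction to solvmanifolds of real type}\label{sec_fast}

From now on $\Hh$ is maximal compact, so all $\G$-invariant solutions are immortal. We write $O(t^{-\infty})$ for $O(t^{-N})$ for all $N$. In this section we prove

\begin{theorem}\label{thm_fast}
There is a solvable Lie group $\Ss$ of real type, acting simply transitively on $M$, with the following property. For every $\G$-invariant solution $g(t)$ there are a diffeomorphism $\psi$ and an $\Ss$-invariant solution $\hat g(t)$, $t\geq t_0$, such that $\psi^*g(t)-\hat g(t)$ and all its covariant derivatives are $O(t^{-\infty})$, uniformly on $M$.
\end{theorem}

Let $\mca$ be the space of $\G$-invariant metrics, that is, of $\Hh$-invariant scalar products on $T_oM=\ggo/\hg$, where $o=e\Hh$. An automorphism of $\ggo$ which fixes $\hg$ pointwise induces a diffeomorphism of $M$ preserving $\mca$. This applies to $\Ad\Z$, where $\Z$ is the identity component of the centralizer of $\Hh$. Since $M$ is equivariantly diffeomorphic to a representation of $\Hh$, the fixed point set of $\Hh$ is connected and equals $\Z\cdot o$.

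Let $\ngo$ be the nilradical of $\ggo$, and $W$ the sum of the composition factors of $\ggo$. Then $\ggo/\ngo=\fg\oplus\zg$, with $\fg$ semisimple and $\zg$ central, acts faithfully on $W$. Write $\zg=\zg_0\oplus\zg_1$, where $\zg_0$ consists of the elements with imaginary spectrum. Identify $\hg$ with its image in $\ggo/\ngo$. Choose Cartan and Iwasawa decompositions $\fg=\fg_+\oplus\fg_-=\fg_+\oplus\ag_\fg\oplus\ngo_\fg$ with $\hg\subset\fg_+\oplus\zg_0$. The semisimple part of $\fg_+$ lifts to $\ggo$, so by maximality of $\Hh$ it equals $[\hg,\hg]$. Thus $\fg_+\oplus\zg_0=\hg+\eg$, where $\eg$ is the center of $\fg_+\oplus\zg_0$, and also the centralizer of $\hg$ in it.

Choose $x\in\eg$ at which no non-zero integral combination of the weights $\lambda$ of $\eg$ on $W$ vanishes. Lift it to $X\in\ggo$ commuting with $\hg$. For $y\in\eg$ let $J(y)$ act by $\lambda(y)$ on the generalized $\lambda(x)$-eigenspace of $\ad X$. These are commuting derivations. They annihilate $\hg$ and preserve all ideals, and $J(y)$ acts on $W$ as $y$ does. Put $J=J(x)$. By Kronecker's theorem $\T(J)$ contains $\exp J(\eg)$. Let $\mca^J=\mca\cap P^J$.

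\begin{lemma}\label{lem_S}
A solvable Lie group $\Ss$ of real type acts simply transitively on $M$ and preserves all metrics in $\mca^J$.
\end{lemma}

\begin{proof}
The Lie algebra $\ggo\rtimes J(\eg)$ acts by Killing fields of these metrics, with isotropy $\hg\oplus J(\eg)$. Let $\eg'$ be a complement of $\eg\cap\hg$ in $\eg$. Let $\sg$ consist of the elements $Y-J(y)$, where $Y\in\ggo$ projects into $\eg'\oplus\zg_1\oplus\ag_\fg\oplus\ngo_\fg$ and $y$ is its $\eg'$-component. Modulo $\ngo$ the elements $y-J(y)$ are central. So $\sg$ is a solvable subalgebra complementary to the isotropy. As $M$ is complete and simply connected, the simply-connected group $\Ss$ acts simply transitively.

An element with non-zero $\ag_\fg$-component has a non-zero real eigenvalue on $\ngo_\fg$. If that component vanishes but the $\zg_1$-component does not, there is a non-imaginary eigenvalue on $\ngo$. All other elements are nilpotent.
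\end{proof}

Let $\jca$ be the set of the conjugates $J^z=\Ad(z)J\Ad(z)^{-1}$, $z\in\Z$, viewed as endomorphisms of $\ggo/\hg$. Put $\zca=\bigcup_{J'\in\jca}\mca^{J'}$.

\begin{lemma}\label{lem_conj}
The sets $\jca$ and $\zca$ are closed. There is $C$ such that
\[
 |J''-J'|_g\le C\,|S_g(J'')|_g\qquad\text{for all }J',J''\in\jca,\ g\in\mca^{J'}.
\]
\end{lemma}

\begin{proof}
Let $\dg$ be the Lie algebra of $\Ad\Z$ acting on $\ggo/\hg$. The affine space $J+\dg$ is $\Z$-invariant. Its elements which are linearly conjugate to $J$ form a closed set $\jca'$. For $J'\in\jca'$ the space $\dg$ is the sum of $[\dg,J']$ and the centralizer of $J'$ in $\dg$. So each nearby element of $J+\dg$ is $\Z$-conjugate to some $J'+F$, with $F$ small and commuting with $J'$. It lies in $\jca'$ only if $F=0$. Thus the $\Z$-orbits in $\jca'$ are open, hence closed. Since the $g$-norm of a $g$-skew element of $\jca$ is constant, $\zca$ is closed too.

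For the estimate we may assume that $J'=J$ and $J''=J^z$. We have $\Ad(z)x=e^{\ad\xi}x$ for some $\xi\in\fg_-$. Hence $\Ad(z)x-x=y+p$, where
\[
 y=(\cosh\ad\xi-1)x\in\fg_+,\qquad p=(\sinh\ad\xi)x\in\fg_- .
\]
In the Cartan norm $|y|\le|p|$. Also $y$ commutes with $\hg$, so $y\in\eg$. The derivation $R=J^z-J-J(y)$ annihilates $\hg$ and acts on $W$ as $p$. Thus $\tr R^2\ge c|p|^2$. As $S_g(R)=S_g(J^z)$, \eqref{eq_sym} gives $|R|_g^2+c|p|^2\le2|S_g(J^z)|_g^2$. Finally $J(y)$ is skew, so $|J(y)|_g\le C|y|$.
\end{proof}

\begin{lemma}\label{lem_close}
Let $t_k\to\infty$. Along a subsequence there are $X_k\in\ggo$ and $J_k\in\jca$ such that $|X_k(o)|_{g(t_k)}=o(\sqrt{t_k})$ and, in $g(t_k)$-orthonormal bases of $T_oM$, both $J_k$ and $-\nabla X_k$ converge to the same skew endomorphism $\bar J$.
\end{lemma}

\begin{proof}
We use the metrics $g(t_k)/t_k$ and apply Proposition \ref{prop_K} to $\hg+\RR X$. The $\Hh$-orbits of the resulting points $p_k$ have diameter tending to zero, and the injectivity radius is bounded below. Passing to centers of mass, we may assume that $\Hh$ fixes $p_k$.

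Let $\ggo=\ggo_0\oplus\ggo_1$ be the Fitting decomposition for $\ad X$, with $\ad X$ nilpotent on $\ggo_0\supset\hg$. Put $\ngo_0=\ngo\cap\ggo_0$. Pass to limits, denoted by bars. Then $\bar X\in\kg$ and $\bar\hg\cong\hg$. The characteristic polynomial of $\ad X$ is fixed, so $\bar\ggo_0\oplus\bar\ggo_1$ is the Fitting decomposition for $\ad\bar X$, and $J$ converges to $\ad\bar X$ on $\bar\ggo$. Let $V_0$ and $V_1$ be the kernel and the image of $\bar J=-\nabla\bar X(\bar p)$. Then $\bar\ggo_0(\bar p)\subset V_0$. Also $\bar\ggo_1(\bar p)=V_1$, since $[\bar X,\ggo']\subset\bar\ggo$ and $\ggo'$ is transitive.

Evaluation at $\bar p$ is injective on $\bar\ngo_0$ by \eqref{eq_lim}. It is also injective on $\bar\ggo_1$. Indeed, semisimple subalgebras persist under small deformations of a Lie bracket \cite{PR67}. So the semisimple part of the compact Lie algebra $\bar\ggo\cap\kg$ embeds in $\ggo$, and hence in $\hg$. It therefore equals $[\bar\hg,\bar\hg]$, which commutes with $\bar X$. Thus $\bar X$ is central in $\bar\ggo\cap\kg$, and $\bar\ggo_1\cap\kg=0$.

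Let $X^\perp$ be the component of $X$ orthogonal to the distribution spanned by $\ngo_0$, and set
\[
 \Sigma_k=\{q:\la X^\perp,Y\ra_q=0\text{ for all }Y\in\ggo_1\}.
\]
The algebra $\ggo_0$ normalizes $\ngo_0$ and $\ggo_1$. Moreover $[\ggo_0,X]\subset\ngo_0$, because $x$ acts semisimply on $\ggo/\ngo$. So $\Sigma_k$ is invariant under the flows of $\ggo_0$.

The equations of $\Sigma_k$ converge smoothly near the base point. The limit equations hold at $\bar p$, and their differential $v\mapsto\la\nabla_v\bar X,\cdot\ra\in\bar\ggo_1^*$ is onto, with kernel $V_0$. So near $p_k$ the sets $\Sigma_k$ are submanifolds of codimension $\dim\ggo_1$, and they converge smoothly. The point $q_k\in\Sigma_k$ nearest to $p_k$ is unique, hence fixed by $\Hh$, and it converges to $\bar p$. By a dimension count $\ggo_0(q_k)=T_{q_k}\Sigma_k$, so $\ggo_0(q_k)\to V_0$. Now $J$ vanishes on $\ggo_0$, and evaluation is uniformly injective on $\ggo_1$. Hence $J$, acting on $T_{q_k}M\cong\ggo/\hg$, converges to $\bar J$. It remains to move $q_k$ to $o$ by an element of $\Z$.
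\end{proof}

The next estimate is in the spirit of symmetry improvement arguments such as \cite{Bre13}.

\begin{lemma}\label{lem_decay}
The distance $\delta(t)=\dist(g(t),\zca)$ is $O(t^{-\infty})$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_close} and Remark \ref{rem_av}, $\delta\to0$. Let $\check g=g(e^A\cdot,e^A\cdot)\in\mca^{J'}$ be a point of $\zca$ nearest to $g=g(t)$, so that $|A|=\delta$. The upper derivative of $\frac12\delta^2$ is at most $\tr(A\Ric_g)$. By minimality, $A$ has $\T(J')$-average zero, and $\tr(A\ad Y)=0$ for $Y$ in the Lie algebra of $\Z$. The first condition gives $\tr(A\Ric_{\check g})=0$. The second says that $\la A,\nabla U\ra=0$ for all $\G$-invariant vector fields $U$.

Such a field satisfies $|\divg U|=|\la\mcv,U\ra|$, where $\mcv$ is the invariant field dual to $\tr\ad$. Since $\mcv$ is a gradient of constant length, Bochner's formula gives $|\mcv|^4/n\le|\nabla\mcv|^2=-\ric(\mcv,\mcv)$. Hence
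\begin{equation}\label{eq_div}
 |\divg U|\le Ct^{-1/2}|U| .
\end{equation}
Applying this to $AU$ with $U=\divg A$, we get $|\divg A|\le Ct^{-1/2}|A|$.

The difference of the connections of $\check g$ and $g$ is
\[
 \Gamma_{ij}^k=\nabla_iA_{jk}+\nabla_jA_{ik}-\nabla_kA_{ij}+O(|A||\nabla A|).
\]
The two volume forms have constant ratio, so $\ric(\check g)_{ij}-\ric(g)_{ij}=\nabla_k\Gamma^k_{ij}-\Gamma^k_{il}\Gamma^l_{kj}$. We pair this with $Ae^{-2A}$ and integrate by parts, estimating the divergence terms by \eqref{eq_div}. This gives
\[
 0=\tr(A\Ric_g)+|\nabla A|^2-2\nabla_kA_{ij}\nabla_iA_{jk}
 +O\big(|A||\nabla A|^2+t^{-1/2}|A||\nabla A|+t^{-1}|A|^2\big).
\]
Up to a divergence and a curvature term, both covered by the error, $\nabla_kA_{ij}\nabla_iA_{jk}$ equals $|\divg A|^2$. For large $t$ we obtain
\[
 (\delta^2)'\le-|\nabla A|^2+C\delta^2/t .
\]

It remains to show that $t|\nabla A|^2/|A|^2\to\infty$ where $A\neq0$. Suppose that this ratio is bounded along some $t_k\to\infty$. Take $X_k,J_k,\bar J$ from Lemma \ref{lem_close}, and assume that $A_k/|A_k|\to\bar A$. Invariance of $A_k$ gives $[\nabla X_k,A_k]=\nabla_{X_k}A_k=o(|A_k|)$, so $\bar A$ commutes with $\bar J$. On the other hand, the distance from $\check g(t_k)$ to the $\T(J_k)$-average of $g(t_k)$ tends to zero. So $J_k'\to\bar J$ by Lemma \ref{lem_conj}. Then $\bar A\neq0$ has $\T(\bar J)$-average zero, a contradiction.
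\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fast}]
As $|\Ric|\le C/t$, we have $t^{-C}g(1)\le g(t)\le t^Cg(1)$ for $t\ge2$. The connection and the Ricci tensor are rational functions on $\mca$ whose denominators are powers of the determinant. So they and their first derivatives are bounded by $t^{C}$ on the unit ball about $g(t)$. In particular, an invariant tensor of size $O(t^{-\infty})$ has all covariant derivatives of this size.

Let $\check g(t)\in\mca^{J_t}$ be a point of $\zca$ nearest to $g(t)$. The solution through $\check g(t)$ stays in $\mca^{J_t}$. By Gronwall's lemma it stays $O(t^{-\infty})$-close to $g(s)$ for $t\le s\le t+t^{-C}$. Lemma \ref{lem_conj} gives $J_s-J_t=O(t^{-\infty})$ for these $s$. Summing, we find $J_\infty\in\jca$ with $J_t-J_\infty=O(t^{-\infty})$. After a fixed pull-back we may assume that $J_\infty=J$. The $\T(J)$-average $\tilde g(t)$ of $g(t)$ then satisfies
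\[
 \dist(\tilde g(t),g(t))=O(t^{-\infty}),\qquad e(t):=|\tilde g'+2\ric(\tilde g)|=O(t^{-\infty}).
\]

The metrics in $\mca^J$ are left-invariant on $\Ss$. By \eqref{eq_real}, $|\mu|^2\le C/t$ on the unit ball about $\tilde g(t)$. So on that ball the Ricci flow vector field of $\mca^J$ has covariant derivative bounded by $C/t$. Let $\hat g_j$ be the solution with $\hat g_j(j)=\tilde g(j)$. Gronwall's lemma, applied backwards, gives
\[
 \dist(\hat g_j(t),\tilde g(t))\le\int_t^\infty(s/t)^Ce(s)\,ds=O(t^{-\infty})
\]
on $[t_0,j]$, with $t_0$ independent of $j$. A subsequential limit as $j\to\infty$ is the required solution $\hat g$.
\end{proof}

\section{Reduction to the shadow}\label{sec_slow}

We now remove the remaining imaginary parts of the roots. Let $\sg=(\RR^n,\mu)$ be of real type, with nilradical $\ngo$. Fix $Y\in\sg$ at which no non-zero integral combination of the forms $\Re\lambda_i$, $\Im\lambda_i$ vanishes. For $U\in\sg$ let $J(U)$ be the derivation acting by $i\Im\lambda(U)$ on the generalized $\lambda(Y)$-eigenspace of $\ad Y$, and put $J=J(Y)$. The subalgebra $\{U-J(U)\}$ of $\sg\rtimes J(\sg)$ is the \emph{shadow} $\sg_0=(\RR^n,\mu_0)$, with bracket
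\[
 \mu_0(U,U')=\mu(U,U')-J(U)U'+J(U')U;
\]
compare \cite{GW88}, \cite{CKL}. It is completely solvable, with roots $\Re\lambda_i$, and it is abelian only if $\sg$ is.

The group $\Ss_0$ acts simply transitively on $\Ss$, and preserves every metric in $P^J$. For such a metric $\mcv$ is fixed by $\T(J)$. So $\mu$ and $\mu_0$ have the same $\Ric$, the same $S(\ad\mcv)$, and hence the same $\Ric^\star$. Replacing $Y$ by another element of $Y+\ngo$ conjugates $J$ by an inner automorphism, since Cartan subalgebras of $\sg$ are conjugate.

\begin{theorem}\label{thm_slow}
Let $g^\star(t)$ solve the unimodular flow on $\Ss$. After pull-back by a fixed inner automorphism, its projection $g_0(t)$ to $P^J$ satisfies
\[
 \dist(g^\star(t),g_0(t))=O(t^{-\epsilon}),\qquad|g_0'+2\ric^\star(g_0)|=O(t^{-1-\epsilon}).
\]
\end{theorem}

We need a positivity property of the Hessian of $E$. It is essentially contained in \cite[Section 8]{BL19}, and we give a short proof.

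\begin{lemma}\label{lem_hess}
At a non-flat solvsoliton bracket $\bar\mu$, the Hessian $Q(A)=|\pi(A)\bar\mu|^2+2\tr(BA^2)$ of $E$ is non-negative. If $Q(A)=0$, then $A$ commutes with $\ad\ag$.
\end{lemma}

\begin{proof}
Normalize as in \eqref{eq_sol}, and write $A=A_0+\sum_{r>0}(A_r+A_r^t)$ with $[D,A_r]=rA_r$. The summands are $Q$-orthogonal. For $r>0$ the image of $A_r$ lies in the nilradical, so $BA_r=0$. Hence
\[
 Q(A_r+A_r^t)=2|\pi(A_r)\bar\mu|^2+4\tr\big(\Ric^\star[A_r,A_r^t]\big)\ge2r|A_r|^2 .
\]
Next let $e_i$ be an orthonormal basis of $\ag$ with $A_0e_i=a_ie_i$. Let $L_i$ and $A_\ngo$ be the restrictions of $\ad e_i$ and $A_0$ to the nilradical. As $L_i$ is normal, $[A_\ngo,L_i]\perp L_i$. Therefore
\[
 Q(A_0)\ge2\sum_i|[A_\ngo,L_i]|^2+4\sum_ia_i^2|S(L_i)|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_slow}]
We may assume that $\sg$ is not nilpotent. From $E'=-2|\Ric^\star|^2$ and \eqref{eq_real} we see that $E$ is comparable to $1/t$. So the brackets of $g^\star(t)/t$ in orthonormal frames are bounded. By \cite[Sections 5 and 6]{BL19}, each of their accumulation points $\bar\mu$ is a non-flat solvsoliton whose nilradical has dimension $\dim\ngo$.

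Let the brackets converge along $t_k\to\infty$, and let $Y_k\in Y+\ngo$ be $g^\star(t_k)$-orthogonal to $\ngo$. In these frames $Y_k$ is bounded, since otherwise $Y_k/|Y_k|$ would subconverge to a nilpotent unit vector in $\ag$. So we may assume that $Y_k\to\bar Y\in\ag$. The elliptic part $J_k$ of $\ad Y_k$ is a fixed polynomial in $\ad Y_k$. It converges to the elliptic part $\bar J$ of the normal operator $\ad\bar Y$, which is skew. Hence $\dist(g^\star(t_k),P^{J_k})\to0$.

Let $J'$ be any conjugate of $J$ by an inner automorphism, and $\delta(t)=\dist(g^\star(t),P^{J'})$. We claim that $(\delta^2)'\le-c\delta^2/t$ when $t$ is large and $\delta$ is small, uniformly in $J'$. Let $\gamma:[0,1]\to P$ be the geodesic from the foot point to $g^\star(t)$, with velocity $A$. By symmetry $(E\circ\gamma)'(0)=0$, so
\[
 (\delta^2)'=-\int_0^1(E\circ\gamma)''.
\]
If the claim fails, we get sequences $t_k$ and $J_k'$ with $\delta_k\to0$, and a limit $\bar A$ of $A_k/|A_k|$ with $Q(\bar A)\le0$. By Lemma \ref{lem_hess}, $\bar A$ commutes with $\bar J$. The $J_k'$ subconverge to a skew endomorphism. Since $J_k'$ and $J_k$ act in the same way on the composition factors of $\sg$, their difference is nilpotent. So this limit is $\bar J$. Then $\bar A$ has $\T(\bar J)$-average zero, a contradiction.

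Taking $J'=J_k$ for one large $k$, we obtain $\delta=O(t^{-\epsilon})$. The vector field of the flow is tangent to $P^{J'}$, and near $g^\star(t)$ it is $O(1/t)$ together with its derivative. So the foot point solves the flow with error $O(\delta/t)$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec_proof}

In this section we combine the two reductions with Theorem \ref{thm_KN}. Let $\Ss$ be the group of Theorem \ref{thm_fast}, and $\Ss_0$ its shadow, with bracket $\mu_0$ and real roots $\lambda_i$. Consider the vector
\[
 v=\big(\tfrac12\mu_0,\tfrac1{\sqrt2}\lambda_1,\dots,\tfrac1{\sqrt2}\lambda_n\big)
 \in\big(\Lambda^2(\RR^n)^*\otimes\RR^n\big)\oplus\big((\RR^n)^*\big)^n,
\]
and let $\Ll$ be the identity component of $\Gl(n)$. By \eqref{eq_E} we have $f_v=E/2$. So the solutions for $v$ are the unimodular flows on $\Ss_0$. Scalar matrices contract $v$. By Lemma \ref{lem_nf} we may choose the basis of $\sg_0$ such that $v$ is in normal form, with diagonal labels $\beta_1,\dots,\beta_m$. Let $\theta^i$ be the dual coframe, and let $-a_{ij}$ be the $i$-th diagonal entry of $\beta_j$. None of these choices involves a solution.

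\begin{proof}[Proof of Theorem \ref{thmA}]
Given $g(t)$, take $\psi$ and $\hat g(t)$ from Theorem \ref{thm_fast}. Pull $\hat g(t)$ back by inner automorphisms of $\Ss$ to a unimodular flow $g^\star(t)$, and apply Theorem \ref{thm_slow}. Identify $\Ss_0$ with $\Ss$ by the orbit map. We obtain diffeomorphisms $\varphi_t$ and left-invariant metrics $g_0(t)$ on $\Ss_0$ such that
\begin{equation}\label{eq_red}
 \big|\nabla^j(\varphi_t^*g(t)-g_0(t))\big|_{g_0(t)}=O(t^{-j/2-\epsilon}),\qquad j\ge0,
\end{equation}
uniformly on $\Ss_0$. For the derivatives we use that $g^\star-g_0$ is $\Ss$-invariant and that the brackets are $O(t^{-1/2})$. If $\Ss_0$ is unimodular, then so is $\Ss$, and $\varphi_t$ is constant.

The curve $g_0(t)$ is an almost solution for $v$. By Theorem \ref{thm_KN}, $g_0(t)\Lambda(t)^{-1}$ converges to a scalar product $(c_{ik})$. Since $\Lambda(t)$ is diagonal with entries $\sqrt{w_i(t)}$, this is the assertion.
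\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thmC}]
If $m=0$, then $\Ss_0$ and $\Ss$ are abelian, and Theorem \ref{thm_fast} gives (i). Let $m\ge1$. Acting with $e^{s\beta_1}$, we normalize $\mm(v_1)=\beta_1/2$. By \eqref{eq_exp} the brackets $\sqrt t\,\Lambda(t)\cdot\mu_0$ converge to a completely solvable bracket $\mu_1$, and $v_1$ is formed from $\mu_1$ and its roots. So $\mu_1\neq0$, and $\mu_1$ satisfies \eqref{eq_sol} with the derivation $D=\beta_1+\Id$.

Derivations of $\mu_1$ take values in the nilradical, so they annihilate $v_1$. In particular $D\mcv=0$. Thus $\ad\mcv$ commutes with $\beta_1$, and by \eqref{eq_zeta} its transpose is a derivation. Hence $\mu_1$ defines a non-flat solvsoliton $(\bar\Ss,\bar g)$.

Put $\rho(t)=t^{-\epsilon}$ if $m=1$, and $\rho(t)=(\log t)^{-1/2}$ otherwise. The curves $[h\,t^{-\beta_1/2}]$, $h\in\Ll_*$, are solutions for $v_1$. Let $\delta(t)$ be the distance from $g_0(t)$ to $P_{\Ll_*}t^{-\beta_1/2}$. By Theorem \ref{thm_KN} we can write
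\[
 g_0(t)=[e^\eta b\,\Lambda(t)],\qquad b\in\Ll_*,\quad\eta\in\pg\cap\pg_*^\perp,\quad|\eta|=\delta,
\]
with $b$ and $\eta$ in compact sets. Along the geodesic $[e^{s\eta}b\Lambda]$ the second derivative of $f_{v_1}$ is $2|e^{s\eta}\eta v_1|^2/t\ge c\delta^2/t$. By \eqref{eq_exp} and Theorem \ref{thm_slow}, $g_0$ solves the equation for $v_1$ with error $O(\rho/t)$. Comparing $g_0$ with the solution through its foot point, we get
\[
 \delta'\le(-c\delta+C\rho)/t .
\]
Thus $\delta=O(\rho)$, after decreasing $\epsilon$. So in an orthonormal frame $g_0(t)/t$ has the bracket
\begin{equation}\label{eq_br}
 \mu(t)=e^\eta b\cdot\big(\sqrt t\,\Lambda(t)\cdot\mu_0\big)=\mu_1+O(\rho(t)).
\end{equation}
Exponential coordinates are global on completely solvable groups, and in them the metric depends smoothly on the bracket. Together with \eqref{eq_red} this proves the convergence and the upper bounds.
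\end{proof}

Corollary \ref{corD} follows. Indeed, if $m=0$, then the metrics of Lemma \ref{lem_S} are flat and $\G$-invariant. If $m\ge1$, then $t\scal(g(t))=\scal(\bar g)+O(\rho(t))$ with $\scal(\bar g)<0$.

\section{The lower bound}\label{sec_lower}

We show here that for $m\ge2$ the second term of \eqref{eq_exp} can be seen in the curvature. Write $\bar\sg=(\RR^n,\mu_1)=\ag\oplus\bar\ngo$. The algebra $\lgo_*$ consists of the derivations commuting with $D$. They vanish on $\ag$, so the symmetric operators $\ad\ag$ are central in $\lgo_*$.

For a bracket $\mu$ let $\Gamma_\mu(u)\in\sog(n)$ be the covariant derivative of left-invariant fields in the direction $u$. It is linear in $\mu$, and
\begin{gather*}
 \mu(u,u')=\Gamma(u)u'-\Gamma(u')u,\qquad R(u,u')=[\Gamma(u),\Gamma(u')]-\Gamma(\mu(u,u')),\\
 \nabla_u\nabla^jR=\Gamma(u)\cdot\nabla^jR .
\end{gather*}
These formulas define a polynomial map $\rca(\mu)=(R,\dots,\nabla^kR)$. We fix $k\ge n^2$.

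\begin{lemma}\label{lem_rigid}
Let $\nu\perp\pi(\glg(n))\mu_1$ satisfy $\pi(D)\nu=0$, and $\pi(\beta)\nu=\nu$ for some $\beta\in\lgo_*$. If $d\rca_{\mu_1}(\nu+\pi(A)\mu_1)=0$ for some $A\in\glg(n)$, then $\nu=0$.
\end{lemma}

\begin{proof}
Let $\ig=\kg\oplus\bar\sg$ be the isometry algebra of $\bar g$, and put $\dot\mu=\nu+\pi(A)\mu_1$. The operators $\Gamma_{\dot\mu}(u)$ annihilate $\nabla^jR$ for $j<k$. By Singer's theorem \cite{Sin60} they lie in $\kg$. In Nomizu's description \cite{Nom60}, $\ig$ consists of the pairs $(u,F)$ with $F\in\Gamma(u)+\kg$, the bracket is
\[
 [(u,F),(u',F')]=(Fu'-F'u,\,[F,F']-R(u,u')),
\]
and $\bar\sg$ is the graph of $\Gamma$. For a linear map $\chi:\bar\sg\to\ig$ set
\[
 \partial\chi(u,u')=[\chi u,u']+[u,\chi u']-\chi[u,u'].
\]
The vanishing of the variation of $R$ says precisely that $\dot\mu=\partial\Gamma_{\dot\mu}$. Since $\partial A=-\pi(A)\mu_1$, we have $\nu=\partial\chi$ for some $\chi$.

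The Ricci flow of $\bar g$ is generated by the derivation $D/2-\ad\mcv$, and it preserves the isometry group. So $D$ extends to a derivation of $\ig$. Grade $\ig$ by the real parts of its eigenvalues. As $\nu$ has degree zero, we may assume that $\chi$ has degree zero. By Lemma \ref{lem_spec} the elements of $\ag+\ig_{>0}$ have real spectrum. So this space meets $\kg$ trivially. It contains $\bar\sg$, whence $\ig_{>0}=\bar\ngo$. Thus $\ig_{\ge0}=\mg\oplus\bar\sg$ with $\mg\subset\kg$, and
\[
 \nu=\partial\phi+\partial F,\qquad\phi(\ag)\subset\mg,\quad\phi(\bar\ngo)=0,\quad F\in\glg(n).
\]

Let $\vartheta$ be the action of $\ig_{\ge0}$ on $\bar\ngo$. For $Z\in\mg$ the derivation $\vartheta(Z)$ is skew and has no components of negative degree, so it has degree zero. Hence $\vartheta(\mg)+\vartheta(\ag)$ is the Lie algebra of degree zero parts of $\vartheta(\ig_{\ge0})$. For $Y\in\ag$ the commutator $[\vartheta Z,\vartheta Y]$ is symmetric, so it lies in $\vartheta(\ag)$. It is also orthogonal to the abelian algebra $\vartheta(\ag)$, hence zero. Therefore $\vartheta(Z)$, extended by zero on $\ag$, belongs to $\lgo_*$.

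Let $\pr:\glg(n)\to\lgo_*$ be the orthogonal projection; it commutes with $\ad\lgo_*$. For $Y\in\ag$ we have $\partial F(Y,\cdot)=[\ad Y,F]+\ad(FY)$. So
\[
 \pr\nu(Y,\cdot)=\vartheta(\phi Y)+\ad(FY)_\ag ,
\]
which is a normal operator. But $\pi(\beta)\nu=\nu$ makes it an eigenvector of $\ad\beta$ with eigenvalue $1$, so it is nilpotent. Thus $\pr\nu(Y,\cdot)=0$.

Finally, $\nu(\ag,\ag)\subset\ag$ by degree, and then $\nu(\ag,\ag)=0$ because $\beta\ag=0$. Also $\partial\phi(\bar\ngo,\bar\ngo)=0$. With an orthonormal basis $Y_i$ of $\ag$ we conclude that
\[
 |\nu|^2=\la\nu,\partial\phi\ra=2\sum_i\la\nu(Y_i,\cdot),\vartheta(\phi Y_i)\ra=0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thmC}]
Suppose that $\Delta(t)=o((\log t)^{-1/2})$ along a sequence of times. By \eqref{eq_red} the same holds for $g_0(t)/t$. Passing to a subsequence in \eqref{eq_br}, we may assume that $b\to b_\infty$ and $\sqrt{\log t}\;\eta\to\eta_\infty$.

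The vector $b_\infty v_2\neq0$ has eigenvalue $1$ for $\beta_1$ and for $\beta=b_\infty\beta_2b_\infty^{-1}\in\lgo_*$. It is orthogonal to $\lgo'v_1$ by Definition \ref{def_nf}. It is orthogonal to the rest of $\glg(n)v_1$ by the eigenvalues of $\beta_1$ and $\beta_2$. Its components in $(\RR^n)^*$ are annihilated by $D$, so they vanish on $\bar\ngo$. They are then annihilated by $\beta$, and must be zero. Hence $b_\infty v_2=(\frac12\nu,0)$, where $\nu\ne0$ satisfies the hypotheses in the first sentence of Lemma \ref{lem_rigid}.

By \eqref{eq_exp} and \eqref{eq_br},
\[
 \mu(t)=\mu_1+(\log t)^{-1/2}\big(\nu+\pi(\eta_\infty)\mu_1+o(1)\big).
\]
Our assumption therefore says that $d\rca_{\mu_1}(\nu+\pi(\eta_\infty)\mu_1)$ is tangent to the orbit $\Or(n)\cdot\rca(\mu_1)$. Since $\rca$ is equivariant, it becomes zero after adding a skew matrix to $\eta_\infty$. Lemma \ref{lem_rigid} gives $\nu=0$, a contradiction.
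\end{proof}

\section{Solvmanifolds of large depth}\label{sec_ex}

We finally construct the examples, by attaching a copy of $\mathrm{Sol}$ to each arrow of a zigzag quiver from \cite{HKKP}. Note that a completely solvable group is its own shadow.

\begin{proof}[Proof of Theorem \ref{thmE}]
Let $k=m-1$. Take the vertices $p\in\{0,1\}^k$. For $1\le j\le k$ and $x\in\{0,1\}^{k-j}$ take an arrow $\alpha$ of \emph{level} $j$, from $s(\alpha)=(0,\dots,0,x)$ to $e(\alpha)=(1,\dots,1,x)$. Let $\sg_0$ have the orthonormal basis $X_\alpha,Y_\alpha^\pm,W_p$ and the non-zero brackets
\[
 [X_\alpha,Y^\pm_\alpha]=\pm Y_\alpha^\pm,\qquad[X_\alpha,W_{s(\alpha)}]=W_{e(\alpha)} .
\]
No arrow starts where another one ends, so the $\ad X_\alpha$ commute. Thus $\sg_0$ is a unimodular, completely solvable Lie algebra.

Write $v=v_1+\dots+v_m$. Here $v_1$ is formed from the brackets $[X_\alpha,Y_\alpha^\pm]$ and the roots, and $v_{j+1}$ from the arrows of level $j$. Let $\beta_1$ be $-1$ on the $X_\alpha$ and zero on the other basis vectors. Let $\beta_{j+1}W_p=(p_j-\frac12)W_p$, with $\beta_{j+1}$ zero on the other basis vectors. Then $\beta_iv_j=v_j$ for $i\le j$.

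We check Definition \ref{def_nf}. The vector $v_1$ describes a product of copies of $\mathrm{Sol}$ with a flat factor, so $\mm(v_1)$ is a multiple of $\beta_1$. Its stabilizer algebra $\lgo_*$ consists of $\glg(W)$, where $W$ is the span of the $W_p$, and of the scalings of the $Y_\alpha^\pm$. The latter act trivially on the remaining $v_j$. For $j\ge1$, the stabilizer of $v_2,\dots,v_{j+1}$ meets $\glg(W)$ in the diagonal matrices whose entries do not depend on $p_1,\dots,p_j$. The moment map of $v_{j+1}$ for $\glg(W)$ is a multiple of the diagonal matrix which is $1$ at the ends of the arrows of level $j$, $-1$ at their starting points, and $0$ elsewhere. Its projection to the previous stabilizer is a positive multiple of $\beta_{j+1}$. The orthogonality conditions hold because $\pi(A)\mu_1$ has no component in $X_\alpha^*\otimes\glg(W)$, and because distinct arrows involve distinct $X_\alpha$.

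So $v$ is in normal form of depth $m$. By Theorem \ref{thm_KN}, along every left-invariant Ricci flow solution $|X_\alpha|^2/t$ and $|Y_\alpha^\pm|^2$ have positive limits, and
\[
 |W_p|^2_{g(t)}\sim c_p\prod_{j=1}^{m-1}\ell_j(t)^{1/2-p_j},\qquad c_p>0 .\qedhere
\]
\end{proof}

\begin{remark}\label{rem_s3}
Consider $\RR\ltimes\RR^2$, where the generator acts by a Jordan block with eigenvalue $1$. This group is of real type. Taking for $v_1$ the diagonal part and for $v_2$ the nilpotent part gives a normal form of depth $2$. Hence every left-invariant solution on it converges to hyperbolic $3$-space at exactly the rate $(\log t)^{-1/2}$. By contrast, if $\Ss_0$ admits a solvsoliton, then Theorem \ref{thmC} applied to that soliton shows that $m\le1$. In that case all $\G$-invariant solutions converge at a polynomial rate.
\end{remark}

\begin{thebibliography}{HKKP23}

\bibitem[BD26]{BD26} \emph{Blow-down limits and collapse of immortal homogeneous Ricci flows}, preprint, arXiv:2612.25646 (2026).

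\bibitem[B\"oh15]{Boh15} C. B\"ohm, \emph{On the long time behavior of homogeneous Ricci flows}, Comment. Math. Helv. \textbf{90} (2015).

\bibitem[BL18]{BL18} C. B\"ohm and R. A. Lafuente, \emph{Immortal homogeneous Ricci flows}, Invent. Math. \textbf{212} (2018).

\bibitem[BL19]{BL19} C. B\"ohm and R. A. Lafuente, \emph{The Ricci flow on solvmanifolds of real type}, Adv. Math. \textbf{352} (2019); arXiv:1707.04186.

\bibitem[BL20]{BL20} C. B\"ohm and R. A. Lafuente, \emph{Real geometric invariant theory}, in: Differential Geometry in the Large, Cambridge Univ. Press, 2020.

\bibitem[BL23]{BL23} C. B\"ohm and R.~A. Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[Bre13]{Bre13} S. Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. \textbf{194} (2013).

\bibitem[CKL+24]{CKL} M. Cowling, V. Kivioja, E. Le Donne, S. Nicolussi Golo and A. Ottazzi, \emph{From homogeneous metric spaces to Lie groups}, C. R. Math. \textbf{362} (2024).

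\bibitem[GW88]{GW88} C. S. Gordon and E. N. Wilson, \emph{Isometry groups of Riemannian solvmanifolds}, Trans. Amer. Math. Soc. \textbf{307} (1988).

\bibitem[HKKP23]{HKKP} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, \emph{Semistability, modular lattices, and iterated logarithms}, J. Differential Geom. \textbf{123} (2023).

\bibitem[Heb98]{Heb98} J. Heber, \emph{Noncompact homogeneous Einstein spaces}, Invent. Math. \textbf{133} (1998).

\bibitem[HSS08]{HSS08} P. Heinzner, G. W. Schwarz and H. St\"otzel, \emph{Stratifications with respect to actions of real reductive groups}, Compos. Math. \textbf{144} (2008).

\bibitem[IN23]{IN23} A. Ib\'a\~nez N\'u\~nez, \emph{Refined Harder-Narasimhan filtrations in moduli theory}, preprint, arXiv:2311.18050.

\bibitem[IJ92]{IJ92} J. Isenberg and M. Jackson, \emph{Ricci flow of locally homogeneous geometries on closed manifolds}, J. Differential Geom. \textbf{35} (1992).

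\bibitem[IJL06]{IJL06} J. Isenberg, M. Jackson and P. Lu, \emph{Ricci flow on locally homogeneous closed 4-manifolds}, Comm. Anal. Geom. \textbf{14} (2006).

\bibitem[Jab15]{Jab15} M. Jablonski, \emph{Homogeneous Ricci solitons}, J. Reine Angew. Math. \textbf{699} (2015).

\bibitem[Laf15]{Laf15} R. A. Lafuente, \emph{Scalar curvature behavior of homogeneous Ricci flows}, J. Geom. Anal. \textbf{25} (2015).

\bibitem[LL14]{LL14} R. Lafuente and J. Lauret, \emph{Structure of homogeneous Ricci solitons and the Alekseevskii conjecture}, J. Differential Geom. \textbf{98} (2014).

\bibitem[Lam26]{Lam26} S. T. Lam, \emph{Semistability and asymptotics of geometric flows}, preprint, arXiv:2606.09235 (2026).

\bibitem[Lau11]{Lau11} J. Lauret, \emph{Ricci soliton solvmanifolds}, J. Reine Angew. Math. \textbf{650} (2011).

\bibitem[Mos55]{Mos55} G. D. Mostow, \emph{Self-adjoint groups}, Ann. of Math. \textbf{62} (1955).

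\bibitem[Nom60]{Nom60} K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960).

\bibitem[PR67]{PR67} S. Page and R. W. Richardson, \emph{Stable subalgebras of Lie algebras and associative algebras}, Trans. Amer. Math. Soc. \textbf{127} (1967).

\bibitem[Pay10]{Pay10} T. L. Payne, \emph{The Ricci flow for nilmanifolds}, J. Mod. Dyn. \textbf{4} (2010).

\bibitem[RS90]{RS90} R. W. Richardson and P. J. Slodowy, \emph{Minimum vectors for real reductive algebraic groups}, J. London Math. Soc. \textbf{42} (1990).

\bibitem[Sin60]{Sin60} I. M. Singer, \emph{Infinitesimally homogeneous spaces}, Comm. Pure Appl. Math. \textbf{13} (1960).

\bibitem[Wil13]{Wil13} M. B. Williams, \emph{Explicit Ricci solitons on nilpotent Lie groups}, J. Geom. Anal. \textbf{23} (2013).

\end{thebibliography}

\end{document}
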